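\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ec}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\abr}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Noise sensitivity on groups of small entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

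\begin{abstract}
We characterize noise sensitivity in total variation for finitely supported random walks of entropy $o(n^{2/3})$, and for random walks with finite second moment on virtually nilpotent groups. In particular the first Grigorchuk group is noise sensitive, as conjectured by Benjamini and Brieussel. We also answer a question of theirs in the negative: a Liouville walk on a group with no virtual homomorphism onto $\Z$ need not be noise sensitive.
\end{abstract}

\maketitle

\section{Introduction}

Take independent elements $\xi_1,\xi_2,\dots$ of a finitely generated group $\Gamma$, each with law $\mu$. Form the {\bf random walk} $w_n=\xi_1\cdots\xi_n$, and write $\mu_n$ for its law. Replace each increment by a fresh sample, independently with probability $\rho$, and call the resulting walk $w_n'$. The pair $(w_n,w_n')$ is a random walk on $\Gamma\times\Gamma$ with step distribution
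\[
\pi^\rho=\rho(\mu\times\mu)+(1-\rho)\mu_{\rm diag},
\]
where $\mu_{\rm diag}$ is the law of $(\xi_1,\xi_1)$. The $\mu$-random walk is {\bf noise sensitive} (in total variation) if
\[
d_n(\rho):=\|\pi^\rho_n-\mu_n\times\mu_n\|_\TV\longrightarrow0\quad\text{for every }\rho\in(0,1).
\]

Benjamini and Brieussel \cite{BB} introduced this notion and found two obstructions for finitely supported $\mu$. One is a homomorphism of $\Gamma$ onto $\Z$. The other is failure of the {\bf Liouville property}, that is, the existence of a non-constant bounded $\mu$-harmonic function. They proved noise sensitivity for a lazy walk on the infinite dihedral group $D_\infty$. Tanaka \cite{T} proved it on every affine Weyl group, for $\mu$ supported exactly on the standard generators and the identity, with the bound $d_n(\rho)\le C(\log n)^m/\sqrt n$. Brieussel and Tanaka \cite{BT} then showed that an aperiodic walk with finite second moment on a virtually abelian group is noise sensitive if and only if the group has no homomorphism onto $\Z$. The proofs in \cite{T,BT} use local central limit theorems. To our knowledge no noise sensitive walk was known on a group that is not virtually abelian.

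Call $\mu$ {\bf generating} if its support generates $\Gamma$ as a semigroup. For such $\mu$ put
\[
p=\gcd\{n\ge1:\mu_n(\id)>0\},\qquad \Gamma_0=\bigcup_{k\ge1}\supp\mu_{kp}.
\]
Then $\Gamma_0$ is a normal subgroup of index $p$. In particular $\Gamma_0=\Gamma$ for aperiodic walks. Let $H$ denote Shannon entropy.

\begin{theorem}\label{Thm:main}
Let $\mu$ be a generating probability measure on a finitely generated group $\Gamma$. Assume one of the following:
\begin{enumerate}
\item $\mu$ is finitely supported and $H(\mu_n)=o(n^{2/3})$;
\item $\Gamma$ is virtually nilpotent and $\mu$ has finite second moment.
\end{enumerate}
Then the $\mu$-random walk is noise sensitive if and only if $\Hom(\Gamma_0,\Z)=0$.
\end{theorem}

Neither symmetry nor aperiodicity is required. Case (2) contains the characterization in \cite{BT}. For affine Weyl groups we improve the rate of \cite{T} to $O(n^{-1}\log n)$, which is optimal up to logarithms (Theorem \ref{Thm:rates} and Remark \ref{Rem:sharp}). Case (1) covers symmetric finitely supported walks on all virtually polycyclic groups, and on some infinite simple groups (Section \ref{Sec:examples}). It also proves \cite[Conjecture 1.6]{BB}.

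\begin{theorem}\label{Thm:Grig}
Every finitely supported generating random walk on the first Grigorchuk group is noise sensitive. Moreover $d_n(\rho)=O(n^{-1/4}\sqrt{\log n})$ for each $\rho\in(0,1)$.
\end{theorem}

For finitely supported $\mu$ the Liouville property is equivalent to $H(\mu_n)=o(n)$ \cite{KV}. One would like this to replace the hypothesis in case (1). Indeed, \cite[Question 1.5]{BB} asks whether a Liouville walk must be noise sensitive when no finite index subgroup maps onto $\Z$. The answer is no.

\begin{theorem}\label{Thm:counter}
Let $\rho_0<1$. In each of the following cases there are a group $\Gamma$ and a symmetric, finitely supported, generating measure $\mu$ with $\mu(\id)>0$ that have the stated properties.
\begin{enumerate}
\item The walk is Liouville, no finite index subgroup of $\Gamma$ maps onto $\Z$, and $\limsup_nd_n(\rho)=1$ for all $\rho\le\rho_0$.
\item For a prescribed $\beta>7/8$ we have $H(\mu_n)=O(n^\beta)$, $\Hom(\Gamma,\Z)=0$, and $\limsup_nd_n(\rho)>0$ for all $\rho\le\rho_0$.
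\end{enumerate}
\end{theorem}

Thus the best exponent in Theorem \ref{Thm:main}(1) lies in $[2/3,7/8]$. We do not determine it. For the entropic version of noise sensitivity no such threshold occurs: Theorem \ref{Thm:entropy} proves \cite[Conjecture 1.7]{BB} whenever $\Hom(\Gamma_0,\Z)=0$.

\subsection*{Outline of the proof of Theorem \ref{Thm:main}}
If a group has no homomorphism onto $\Z$, then first differences of functions on it are controlled by second differences. So the effect of changing one increment is bounded by a product of two gradients, one from the past and one from the future. Each squared gradient is bounded by an entropy increment, which is at most about $H(\mu_n)/n$. Bounds of this last kind are well known \cite{EK,BDKY}.

We condition on the increments that the two walks share, which makes the walks independent. By the product bound, $w_n'$ carries about $(H(\mu_n)/n)^2$ information on a typical shared increment. An energy estimate shows that only a fraction $H(\mu_n)/n$ of it reaches $w_n$. Summing over the increments gives $d_n(\rho)^2$ of order at most $H(\mu_n)^3/n^2$.

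\subsection*{Organization}
Section \ref{Sec:pre} contains the algebraic input and the entropy bounds. Section \ref{Sec:dec} proves the decoupling estimates, and Section \ref{Sec:app} deduces Theorems \ref{Thm:main} and \ref{Thm:Grig}. Theorem \ref{Thm:counter} is proved in Section \ref{Sec:counter}. Appendix \ref{App} treats the easy direction of Theorem \ref{Thm:main}.

\subsection*{Notations}
Juxtaposition of measures denotes convolution, and $\abr{P,f}=\sum_xP(x)f(x)$. We write $h(P,Q)=\|\sqrt P-\sqrt Q\|_2$, and $D(P\|Q)$ for relative entropy. Recall that $\|P-Q\|_1\le2h(P,Q)$ and $h(P,Q)^2\le D(P\|Q)$. Mutual information is denoted by $I$. Positive constants $c,C$ may depend on the group, the step distributions and $\rho$, but never on time.

\section{Preliminaries}\label{Sec:pre}

\subsection{Rigid sets}
Let $B\ni\id$ be a finite set generating $\Gamma$ as a semigroup, and let $|g|$ be the least $k\ge0$ with $g\in B^k$. For a real function $\phi$ put
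\[
\partial\phi(u,v)=\phi(uv)-\phi(u)-\phi(v)+\phi(\id).
\]
We call $B$ {\bf rigid} if every $\phi:B\to\R$ with $\partial\phi(u,v)=0$ whenever $u,v,uv\in B$ is constant. Write $\osc_B\phi=\max_B\phi-\min_B\phi$. Since $\R^B$ has finite dimension, a rigid set satisfies
\begin{equation}\label{Eq:rigid}
\osc_B\phi\le C\max_{u,v,uv\in B}|\partial\phi(u,v)|\quad\text{for all }\phi:B\to\R.
\end{equation}

\begin{lemma}\label{Lem:rigid}
Suppose $\Hom(\Gamma,\Z)=0$, and let $T\ni\id$ be a finite set generating $\Gamma$ as a semigroup. Then $T^k$ is rigid for all large $k$.
\end{lemma}

\begin{proof}
Let $V_k$ be the space of $\phi:T^k\to\R$ with $\phi(uv)=\phi(u)+\phi(v)$ whenever $u,v,uv\in T^k$. Such a function is determined by its restriction to $T$. Hence the $V_k$ form a decreasing sequence of subspaces of $\R^T$. An element of their intersection extends to a homomorphism $\Gamma\to\R$, which must be zero. So $V_k=0$ for large $k$.
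\end{proof}

\subsection{Environments and entropy}\label{Sec:env}
To handle periodic walks we allow more general couplings than $\pi^\rho$. We work under the following assumption.
\begin{itemize}
\item[(A)] The measure $\mu$ has finite second moment, and its support contains a rigid set $B$. The measure $\pi$ on $\Gamma\times\Gamma$ has both marginals $\mu$, and $\pi\ge\rho(\mu\times\mu)$ for some $\rho\in(0,1)$.
\end{itemize}

Write $\pi=\rho(\mu\times\mu)+(1-\rho)\theta$. The {\bf environment} $\omega=(\omega_i)$ is an i.i.d.\ sequence in which $\omega_i$ is a symbol $*$ with probability $\rho$, and otherwise a sample of $\theta$. Set
\[
(\nu_i,\nu_i')=(\mu,\mu)\ \text{ if }\omega_i=*,\qquad(\nu_i,\nu_i')=(\delta_x,\delta_y)\ \text{ if }\omega_i=(x,y).
\]
Given $\omega$, sample all $\xi_i\sim\nu_i$ and $\xi_i'\sim\nu_i'$ independently. Their products $(w_n,w_n')$ form a $\pi$-random walk. The random measures $Q_k=\nu_1\cdots\nu_k$ and $Q_k'=\nu_1'\cdots\nu_k'$ have the same law, and $\pi_k=\E[Q_k\times Q_k']$. Put
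\[
H_k=H(\mu_k),\quad \wt H_k=\E H(Q_k),\quad \Delta_k=H_k-H_{k-1},\quad\wt\Delta_k=\wt H_k-\wt H_{k-1}.
\]
For probability measures $P,Q$ define the right and left gradients
\[
\eps_R(P)=\max_{u\in B}h(P\delta_u,P),\qquad \eps_L(Q)=\max_{v\in B}h(\delta_vQ,Q).
\]
By the triangle inequality,
\begin{equation}\label{Eq:Lip}
\|P\delta_g-P\|_1\le2|g|\,\eps_R(P)\quad\text{for all }g\in\Gamma.
\end{equation}

\begin{lemma}\label{Lem:ent}
The sequences $\Delta_k$ and $\wt\Delta_k$ are non-increasing, and $\wt H_k\le H_k$. In particular $\Delta_k,\wt\Delta_k\le H_k/k$. Moreover, for $k\ge1$,
\[
\eps_R(\mu_{k-1})^2\le C\Delta_k,\qquad \E\,\eps_L(Q_{k-1})^2\le C\wt\Delta_k.
\]
\end{lemma}

\begin{proof}
Concavity of entropy gives $\wt H_k\le H_k$. For measures of finite entropy,
\[
H(\nu Q)-H(Q)=\sum_v\nu(v)D(\delta_vQ\,\|\,\nu Q).
\]
The right side is non-negative. It does not increase when $Q$ is convolved on the right with a probability measure. For $\nu=\mu$ it is at least $c\max_{v\in B}h(\delta_vQ,\mu Q)^2$, hence at least $c'\eps_L(Q)^2$ because $\id\in B$.

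Take $\nu=\nu_1$ and $Q=\nu_2\cdots\nu_k$. Since $\nu_1=\mu$ with probability at least $\rho$, independently of $Q$, the claims on $\wt\Delta_k$ follow by taking expectations. The claims on $\Delta_k$ follow in the same way, with left and right exchanged.
\end{proof}

\subsection{Passing to a convolution power}

\begin{lemma}\label{Lem:red}
Let $\mu$ be generating with finite second moment, let $\Hom(\Gamma_0,\Z)=0$, and let $\rho\in(0,1)$. There is a multiple $r$ of $p$ such that $(\Gamma_0,\mu_r,\pi^\rho_r)$ satisfies {\rm(A)} with $B$ symmetric. If $\mu$ is finitely supported, we may instead arrange $B=\supp\mu_r$. In both cases, for $kr\le n<(k+1)r$,
\begin{equation}\label{Eq:red}
d_n(\rho)\le d_{kr}(\rho)+C\big(H(\mu_{(k+1)r})-H(\mu_{kr})\big).
\end{equation}
\end{lemma}

\begin{proof}
Each element of $\Gamma_0$ lies in $\supp\mu_{kp}$ for all large $k$. So for some multiple $r_0$ of $p$, the support of $\mu_{r_0}$ contains a finite symmetric generating set $T\ni\id$ of $\Gamma_0$. Apply Lemma \ref{Lem:rigid} to $T$, or to $\supp\mu_{r_0}$ in the second case, and let $r$ be the resulting multiple of $r_0$. Since $\pi^\rho_r\ge\rho^r(\mu_r\times\mu_r)$, assumption (A) holds.

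Let $j=n-kr$ and $\sigma=\pi_j^\rho-\mu_j\times\mu_j$. Then $d_n(\rho)\le d_{kr}(\rho)+\|(\mu_{kr}\times\mu_{kr})\sigma\|_1$. Fix $z\in\supp\mu_j$. Both marginals of $\sigma$ vanish, so
\[
\sigma=\sum_{x,y}\sigma(x,y)\,(\delta_x-\delta_z)\times(\delta_y-\delta_z).
\]
For $x\in\supp\mu_j$ we have $xz^{-1}\in\Gamma_0$. By \eqref{Eq:Lip},
\[
\|(\mu_{kr}\times\mu_{kr})\sigma\|_1\le4\eps_R(\mu_{kr})^2\sum_{x,y}|\sigma(x,y)|\,|xz^{-1}|\,|yz^{-1}|.
\]
The sum is finite by the moment assumption. Lemma \ref{Lem:ent} for $\mu_r$ now gives \eqref{Eq:red}.
\end{proof}

\section{Decoupling estimates}\label{Sec:dec}

Assumption (A) is in force throughout this section.

\subsection{The information on one increment}
In this subsection and the next, $B=\supp\mu$. Fix $n$. For $0\le i\le n$ let
\[
\Fc_i=\sigma(w_n',\omega_{i+1},\dots,\omega_n).
\]
Let $i\ge1$. The pair $(\omega_i,\xi_i')$ is independent of the variables with other indices. Hence $\omega_i$ and $\Fc_i$ are conditionally independent given $\xi_i'$. Also $\xi_i'$ has law $\mu$ whether or not $\omega_i=*$. Therefore
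\begin{equation}\label{Eq:star}
\text{the event $\{\omega_i=*\}$ is independent of $\Fc_i$.}
\end{equation}
Let $\hat\mu_i$ be the conditional law of $\xi_i'$ given $\Fc_i$, and put
\[
\chi_i=\sum_{v\in B}\frac{(\hat\mu_i(v)-\mu(v))^2}{\mu(v)}.
\]

\begin{lemma}\label{Lem:info}
For $1\le i\le n$ we have $\E\chi_i\le C\Delta_i\wt\Delta_{n+1-i}$.
\end{lemma}

\begin{proof}
Condition on $\omega_{i+1},\dots,\omega_n$. Put $P=\mu_{i-1}$, $Q=\nu'_{i+1}\cdots\nu_n'$, $R_g=P\delta_gQ$ and $R=P\mu Q$. Then $w_n'$ has law $R$, and $\hat\mu_i(v)=\mu(v)R_v(w_n')/R(w_n')$. With $\phi_z(g)=R_g(z)$, the conditional expectation of $\chi_i$ is therefore at most
\begin{equation}\label{Eq:chi}
\sum_{z:\,R(z)>0}\frac{(\osc_B\phi_z)^2}{R(z)}.
\end{equation}
We have $\partial\phi_z(u,v)=\big((P\delta_u-P)(\delta_vQ-Q)\big)(z)$. Let $E_{u,v}$ be the convolution of the functions $(\sqrt{P\delta_u}-\sqrt P)^2$ and $(\sqrt{\delta_vQ}-\sqrt Q)^2$. For $s,t\ge0$ we have $(s-t)^2\le2(\sqrt s-\sqrt t)^2(s+t)$. So for $u,v,uv\in B$ the Cauchy--Schwarz inequality gives
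\[
\partial\phi_z(u,v)^2\le4E_{u,v}(z)\,(R_{uv}+R_u+R_v+R_\id)(z)\le CE_{u,v}(z)R(z).
\]
By \eqref{Eq:rigid}, the sum \eqref{Eq:chi} is at most $C\sum_{u,v\in B}\|E_{u,v}\|_1\le C'\eps_R(P)^2\eps_L(Q)^2$. Take expectations and apply Lemma \ref{Lem:ent}.
\end{proof}

\subsection{An energy estimate}
For a probability measure $P$ and a bounded function $f$ on $\Gamma$, let
\[
\Ec_P(f)=\sum_xP(x)\Var_{u\sim\mu}f(xu).
\]

\begin{lemma}\label{Lem:energy}
If $\kappa$ is a signed measure on $B$ of total mass zero, then
\[
|\abr{P\kappa,f}|\le C\|\kappa\|_1\,\eps_R(P)\,\Ec_P(f)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $\phi(g)=\abr{P\delta_g,f}$, so that $|\abr{P\kappa,f}|\le\|\kappa\|_1\osc_B\phi$. We have
\[
\partial\phi(u,v)=\sum_x(P\delta_u-P)(x)\big(f(xv)-f(x)\big).
\]
For $u,v,uv\in B$, the Cauchy--Schwarz inequality bounds its square by
\[
2\eps_R(P)^2\sum_xP(x)\Big[\big(f(xuv)-f(xu)\big)^2+\big(f(xv)-f(x)\big)^2\Big].
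\]
Since $\id,u,v,uv$ lie in the finite support of $\mu$, the last sum is at most $C\Ec_P(f)$. Now apply \eqref{Eq:rigid}.
\end{proof}

\begin{theorem}\label{Thm:dec}
Assume {\rm(A)} with $B=\supp\mu$. For all $n\ge1$,
\begin{align}
\|\pi_n-\mu_n\times\mu_n\|_\TV^2&\le C\sum_{i=1}^n\Delta_i^2\,\wt\Delta_{n+1-i},\label{Eq:dec}\\
I(w_n;w_n')&\le CH_n^2/n.\label{Eq:MI}
\end{align}
\end{theorem}

\begin{proof}
Fix $F:\Gamma\times\Gamma\to[0,1]$. For $0\le i\le n$ define the $\Fc_i$-measurable function
\[
f_i(x)=\sum_y(\nu_{i+1}\cdots\nu_n)(y)\,F(xy,w_n').
\]
The two walks are independent given $\omega$. Hence
\begin{equation}\label{Eq:ends}
\E\abr{\mu_0,f_0}=\abr{\pi_n,F},\qquad\E\abr{\mu_n,f_n}=\abr{\mu_n\times\mu_n,F}.
\end{equation}
Put $\kappa_i=\E[\nu_i\mid\Fc_i]-\mu$. By conditional independence,
\[
\kappa_i=\sum_{v\in B}\big(\hat\mu_i(v)-\mu(v)\big)\,\E[\nu_i\mid\xi_i'=v].
\]
Thus $\|\kappa_i\|_1^2\le\|\hat\mu_i-\mu\|_1^2\le\chi_i$.

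We compare consecutive times. We have $f_{i-1}(x)=\sum_u\nu_i(u)f_i(xu)$. Since $\nu_i$ is a point mass unless $\omega_i=*$, we also have
\[
f_{i-1}(x)^2=\sum_u\nu_i(u)f_i(xu)^2-\mathbf 1_{\{\omega_i=*\}}\Var_{u\sim\mu}f_i(xu).
\]
Integrate both identities against $\mu_{i-1}$ and condition on $\Fc_i$. Using \eqref{Eq:star} we obtain
\begin{align}
\E\abr{\mu_{i-1},f_{i-1}}-\E\abr{\mu_i,f_i}&=\E\abr{\mu_{i-1}\kappa_i,f_i},\label{Eq:lin}\\
\E\abr{\mu_{i-1},f_{i-1}^2}-\E\abr{\mu_i,f_i^2}&=\E\abr{\mu_{i-1}\kappa_i,f_i^2}-\rho\,\E\,\Ec_{\mu_{i-1}}(f_i).\label{Eq:quad}
\end{align}

Let $\Sigma$ be the sum in \eqref{Eq:dec}, and let $\mathcal D=\sum_{i=1}^n\E\,\Ec_{\mu_{i-1}}(f_i)$. Since $0\le f_i\le1$, we have $\Ec_P(f_i^2)\le4\Ec_P(f_i)$. Lemmas \ref{Lem:energy}, \ref{Lem:ent} and \ref{Lem:info} and the Cauchy--Schwarz inequality give, for $m=1,2$,
\[
\sum_{i=1}^n\E\,|\abr{\mu_{i-1}\kappa_i,f_i^m}|\le C\Big(\sum_{i=1}^n\Delta_i\,\E\chi_i\Big)^{1/2}\mathcal D^{1/2}\le C'\sqrt{\Sigma\mathcal D}.
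\]
Summing \eqref{Eq:quad} yields $\rho\mathcal D\le1+C\sqrt{\Sigma\mathcal D}$, and so $\mathcal D\le C(1+\Sigma)$. Summing \eqref{Eq:lin} and using \eqref{Eq:ends} then yields
\[
|\abr{\pi_n-\mu_n\times\mu_n,F}|\le C\sqrt{\Sigma(1+\Sigma)}.
\]
This proves \eqref{Eq:dec} when $\Sigma\le1$. For $\Sigma>1$ there is nothing to prove.

For \eqref{Eq:MI}, the chain rule and the data processing inequality give
\[
I(w_n;w_n')\le I(\omega_1,\dots,\omega_n;w_n')=\sum_{i=1}^nI(\omega_i;\Fc_i)\le\sum_{i=1}^nI(\xi_i';\Fc_i)\le\sum_{i=1}^n\E\chi_i.
\]
For each $i$, one of $\Delta_i$ and $\wt\Delta_{n+1-i}$ is at most $2H_n/n$. Hence $\sum_i\Delta_i\wt\Delta_{n+1-i}\le4H_n^2/n$, and Lemma \ref{Lem:info} concludes the proof.
\end{proof}

\subsection{Groups of polynomial growth}
Now $B$ is symmetric and $\mu$ may have infinite support. Suppose that $\phi:\Gamma\to\R$ satisfies $|\partial\phi(g,s)|\le\eta|g|$ for all $g\in\Gamma$ and $s\in B$. Then \eqref{Eq:rigid} and induction on $|g|$ give $|\phi(g)-\phi(\id)|\le C\eta|g|^2$.

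By \eqref{Eq:Lip}, this applies to $\phi(g)=\abr{P\delta_gQ,f}$ with $\|f\|_\infty\le1$ and $\eta=4\eps_R(P)\eps_L(Q)$. If $P$ has finite first moment, it also applies to $\phi(g)=\sum_xP(x)|xg|$ with $\eta=2\eps_R(P)$. We obtain
\begin{align}
\|P(\delta_g-\delta_\id)Q\|_1&\le C|g|^2\eps_R(P)\eps_L(Q),\label{Eq:two}\\
\textstyle\sum_xP(x)(|xg|-|x|)&\le C|g|^2\eps_R(P).\label{Eq:drift}
\end{align}

\begin{lemma}\label{Lem:Nash}
If $\Gamma$ is virtually nilpotent, then $\Delta_k,\wt\Delta_k\le C/k$.
\end{lemma}

\begin{proof}
We adapt the entropy argument of Nash \cite{Nash}. The claim is clear for finite groups. Otherwise $|B^k|\asymp k^d$ for some $d\ge1$, and every probability measure $Q$ satisfies the Nash inequality (see \cite[Section 14]{W})
\[
\|Q\|_2^{2+4/d}\le C\sum_{s\in B}\|\delta_sQ-Q\|_2^2.
\]
It follows that
\[
\|\mu Q\|_2^2=\|Q\|_2^2-\tfrac12\sum_{u,v}\mu(u)\mu(v)\|\delta_uQ-\delta_vQ\|_2^2\le\|Q\|_2^2-c\|Q\|_2^{2+4/d}.
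\]
By Jensen's inequality, $y_k=\E\|Q_k\|_2^2$ satisfies $y_{k+1}\le y_k-c\rho y_k^{1+2/d}$. Hence $y_k\le Ck^{-d/2}$. Since $H(Q)\ge-\log\|Q\|_2^2$, we get
\begin{equation}\label{Eq:low}
H_k\ge\wt H_k\ge\tfrac d2\log k-C.
\end{equation}

Let $m_k=1+\E|w_k|$. Comparing $\mu_k$ with the probability measure proportional to $e^{-|g|/m_k}$ gives $H_k\le d\log m_k+C$. Put $M_n=\max_{1\le k\le n}m_k/\sqrt k\ge1$. For $2\le k\le n$, monotonicity and \eqref{Eq:low} give
\[
\Delta_k\le\frac2k\big(H_k-H_{\lfloor k/2\rfloor}\big)\le\frac{C(1+\log M_n)}k.
\]
The final bound also holds for $k=1$. By \eqref{Eq:drift} and Lemma \ref{Lem:ent}, $m_k-m_{k-1}\le C\sqrt{\Delta_k}$. Summing gives $M_n\le C\sqrt{1+\log M_n}$, so $M_n$ is bounded. Thus $H_k$ and $\wt H_k$ both equal $\frac d2\log k+O(1)$. Their increments are non-increasing, and the claim follows.
\end{proof}

\begin{theorem}\label{Thm:nil}
Assume {\rm(A)} with $B$ symmetric and $\Gamma$ virtually nilpotent. Then $\|\pi_n-\mu_n\times\mu_n\|_\TV\to0$. If $\mu$ has finite fourth moment, this distance is $O(n^{-1}\log n)$.
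\end{theorem}

\begin{proof}
Let $\sigma=\pi-\mu\times\mu$. Its marginals vanish, so $\sigma=\sum_{x,y}\sigma(x,y)(\delta_x-\delta_\id)\times(\delta_y-\delta_\id)$. Telescoping gives
\[
\pi_n-\mu_n\times\mu_n=\sum_{i=1}^n(\mu_{i-1}\times\mu_{i-1})\,\sigma\,\E[Q_{n-i}\times Q'_{n-i}].
\]
Use $|\sigma|\le\pi+\mu\times\mu$ and $2st\le s^2+t^2$, then \eqref{Eq:two} and Lemmas \ref{Lem:ent} and \ref{Lem:Nash}. This gives
\begin{align*}
\|\pi_n-\mu_n\times\mu_n\|_1&\le2\sum_x\mu(x)\sum_{i=1}^n\E\|\mu_{i-1}(\delta_x-\delta_\id)Q_{n-i}\|_1^2\\
&\le C\sum_x\mu(x)\sum_{i=1}^n\min\Big\{1,\frac{|x|^4}{i(n+1-i)}\Big\}.
\end{align*}
The inner sum is at most $C|x|^4n^{-1}\log(n+1)$, which proves the second claim. It is also at most $|x|^2\sum_i(i(n+1-i))^{-1/2}\le C|x|^2$. The first claim follows by dominated convergence.
\end{proof}

\section{Applications to the noise sensitivity problem}\label{Sec:app}

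\subsection{The characterization and rates}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Necessity of $\Hom(\Gamma_0,\Z)=0$ is Proposition \ref{Prop:hom}. For sufficiency, apply Lemma \ref{Lem:red}. The last term of \eqref{Eq:red} is $O(H(\mu_n)/n)$, and in case (2) it is $O(1/n)$ by Lemma \ref{Lem:Nash}. So it suffices to treat $(\Gamma_0,\mu_r,\pi_r^\rho)$.

In case (2) we apply Theorem \ref{Thm:nil}. In case (1), Lemma \ref{Lem:ent} gives $\Delta_k,\wt\Delta_k=o(k^{-1/3})$. The sums $\sum_{i=1}^ni^{-2/3}(n+1-i)^{-1/3}$ are bounded, and in each term one of $i$ and $n+1-i$ is at least $n/2$. Hence the right side of \eqref{Eq:dec} tends to zero.
\end{proof}

\begin{theorem}\label{Thm:rates}
Let $\mu$ be finitely supported and generating, let $\Hom(\Gamma_0,\Z)=0$, and let $\rho\in(0,1)$. Then
\[
d_n(\rho)=\begin{cases}
O(n^{3\beta/2-1})&\text{if $H(\mu_n)=O(n^\beta)$ with $1/2<\beta<2/3$},\\
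O(n^{-1/4}\sqrt{\log n})&\text{if $H(\mu_n)=O(\sqrt n)$},\\
O(n^{-1}\log n)&\text{if $\Gamma$ is virtually nilpotent}.
\end{cases}
\]
\end{theorem}

\begin{proof}
Reduce as in the preceding proof. The sum $\sum_ii^{2\beta-2}(n+1-i)^{\beta-1}$ is $O(n^{3\beta-2})$ for $\beta>1/2$, and $O(n^{-1/2}\log n)$ for $\beta=1/2$. So \eqref{Eq:dec} gives the first two bounds. Theorem \ref{Thm:nil} gives the third.
\end{proof}

\begin{remark}\label{Rem:sharp}
For the walks on affine Weyl groups considered in \cite{T}, we have $d_n(\rho)\ge c/(n\log n)$ for $\rho\in(0,1)$ and large $n$. Write the affine action as $g.x=\sigma(g)x+b(g)$. The representation $\sigma$ has no nonzero invariant vector and $\mu(\id)>0$, so $\|\E\sigma(\xi_1)\|<1$. We may therefore choose the origin so that $\E b(\xi_1)=0$. Then $b(w_n)$ is a martingale with bounded increments, and
\[
\E[b(w_n)\otimes b(w_n')]=(1-\rho)\sum_{i=0}^{n-1}T^i\,\E[b(\xi_1)\otimes b(\xi_1)],\qquad T=\E[\sigma(\xi_1)\otimes\sigma(\xi_1')].
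\]
As $\|T\|<1$, this has a nonzero limit. The same expectation under $\mu_n\times\mu_n$ is zero. By Azuma's inequality, truncating $b$ at norm $C\sqrt{n\log n}$ changes both expectations by $o(1)$. This gives the lower bound.
\end{remark}

The walk is called {\bf entropy noise sensitive} in \cite{BB} if $I(w_n;w_n')=o(H(\mu_n))$ for every $\rho\in(0,1)$.

\begin{theorem}\label{Thm:entropy}
Let $\Gamma$ be infinite, and let $\mu$ be finitely supported and generating, with $\Hom(\Gamma_0,\Z)=0$. The walk is entropy noise sensitive if and only if it is Liouville.
\end{theorem}

\begin{proof}
Entropy noise sensitivity implies the Liouville property by \cite[Theorem 1.2]{BB}. Conversely, apply \eqref{Eq:MI} to $\mu_r$. The last fewer than $r$ steps add at most $rH(\mu)$ to the mutual information. So $I(w_n;w_n')\le C(1+H(\mu_n)^2/n)$. This is $o(H(\mu_n))$, because $H(\mu_n)\to\infty$ and $H(\mu_n)=o(n)$.
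\end{proof}

\subsection{Examples}\label{Sec:examples}

\subsubsection{Slow decay of return probabilities}
For symmetric finitely supported $\mu$, Peres and Zheng \cite{PZ} prove that $\mu_{2n}(\id)\ge\exp(-Cn^\gamma)$ with $0<\gamma<1/2$ implies $H(\mu_n)=O(n^{\gamma/(1-\gamma)})$. So Theorem \ref{Thm:main} applies when $\gamma<2/5$. The value $\gamma=1/3$ is admissible for virtually polycyclic groups, and for $F\wr D_\infty$ with $F$ finite (see \cite{PZ}). For instance, every aperiodic, symmetric, finitely supported generating walk on $(\Z/2)\wr D_\infty$ is noise sensitive. This group has exponential growth.

\subsubsection{Simple groups}
The commutator subgroup of the topological full group of the Fibonacci subshift is infinite, simple and finitely generated. Matte Bon \cite{MB} shows that symmetric finitely supported walks on it have entropy at most $n^{1/2+o(1)}$. Hence all generating walks of this kind are noise sensitive.

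\subsubsection{The first Grigorchuk group}\label{Sec:Grig}
The group $G=\abr{a,b,c,d}$ acts on binary words from the right. The generator $a$ flips the first letter, and recursively $b=(a,c)$, $c=(a,d)$, $d=(\id,b)$. It is a torsion group, it is transitive on words of each length, and $\{\id,b,c,d\}$ is a subgroup \cite[Chapter VIII]{dlH}. Sections are defined by $(vx)g=(vg)(x\,g|_v)$, so that $(gg')|_v=g|_v\,g'|_{vg}$.

On a word $1^j0x\cdots$, exactly two of $b,c,d$ flip the letter $x$, and the third acts trivially. Therefore the Schreier graph on $V=\{0,1\}^k$, with loops and multiplicities ignored, is a path with endpoints $1^k$ and $1^{k-1}0$. The sections of the generators lie in $\{\id,b,c,d\}$ at $1^k$ and in $\{\id,a\}$ at $1^{k-1}0$. They are trivial at all other points of $V$.

The next bound appears for a particular symmetric measure in \cite[Corollary 6.3]{BE}. We follow the resistance method used for symmetric measures in \cite{AAMV}. Symmetry is replaced by a sector inequality, as in the theory of centered walks \cite{Mat}.

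\begin{lemma}\label{Lem:Grig}
Every finitely supported generating measure $\mu$ on $G$ has $H(\mu_n)=O(\sqrt n)$.
\end{lemma}

\begin{proof}
Let $L$ bound the word lengths and the orders of the elements of $\supp\mu$, and let $2^k\ge4(L+1)$. Give $V$ its uniform probability measure, with inner product $(\cdot,\cdot)$. Put $T_gf(v)=f(vg)$ and $T=\sum_g\mu(g)T_g$, and let
\[
\Ec(f)=(f,f-Tf)=\tfrac12\sum_g\mu(g)\|f-T_gf\|^2.
\]
For $g\in\supp\mu$, let $\bar\phi$ be the average of a function $\phi$ over $\abr g$. Then $\|\phi-\bar\phi\|\le L\|\phi-T_g\phi\|$, and $\bar\phi$ is orthogonal to $f-T_gf$. Hence
\begin{equation}\label{Eq:sector}
|(\phi,f-Tf)|\le2L\sqrt{\Ec(\phi)\Ec(f)}.
\end{equation}

Let $U_0$ and $U_1$ be the $L$-neighborhoods of $1^k$ and $1^{k-1}0$ in the path. Let $f(v)$ be the probability that the chain $(vw_j)_{j\ge0}$ hits $U_1$ before $U_0$. Let $\phi$ be $0$ on $U_0$, $1$ on $U_1$, and linear in between, so that $\Ec(\phi)\le C4^{-k}$. Since $f-Tf$ vanishes outside $U_0\cup U_1$, we have $\Ec(f)=(\phi,f-Tf)$. Thus \eqref{Eq:sector} gives $\Ec(f)\le C4^{-k}$.

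Let $N_v$ count the times $0\le j<n$ at which $vw_j\in U_1$ and the next visit to $U_0\cup U_1$ is in $U_0$. The uniform measure is stationary, so
\[
\sum_{v\in V}\E N_v=n\sum_{v\in U_1}(1-Tf(v))=n2^k\Ec(f)\le Cn2^{-k}.
\]
Consider the product $w_n|_v=\prod_j\xi_j|_{vw_{j-1}}$. Its $j$th factor lies in $\{\id,b,c,d\}$ if $vw_{j-1}\in U_0$, lies in $\{\id,a\}$ if $vw_{j-1}\in U_1$, and is trivial otherwise. So $w_n|_v$ has word length at most $2N_v+2$.

The entropy of a random element of $G$ is at most a constant times one plus its mean length. The element $w_n$ is determined by its sections on $V$ and its action on $V$, and the latter has at most $2^{2^k}$ possible values. Therefore $H(\mu_n)\le C(2^k+n2^{-k})$. Choose $4^k\asymp n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Grig}]
No subgroup of the torsion group $G$ maps onto $\Z$. Combine Lemma \ref{Lem:Grig} with Theorem \ref{Thm:rates}.
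\end{proof}

\section{Liouville walks that are not noise sensitive}\label{Sec:counter}

\subsection{Permutational wreath products}
Let a group $K$ act transitively from the right on a set $Y$ with base point $o$. An element $g$ of $A\wr_YK$ consists of $\bar g\in K$ and of {\bf lamps} $g_y\in A$ for $y\in Y$, finitely many of them nontrivial. Multiplication is given by $\overline{gg'}=\bar g\bar g'$ and $(gg')_y=g_y\,g'_{y\bar g}$. Let $A_y$ be the copy of $A$ at $y$, and identify $A$ with $A_o$.

Given symmetric, finitely supported, generating measures $\alpha$ on $A$ and $\lambda$ on $K$, we use the measure $\mu=(\alpha+\lambda)/2$. Let $q(n)$ be the probability that the $\lambda$-chain on $Y$, started at $o$, avoids $o$ at times $1,\dots,n$. The following lemma is a standard recurrence argument.

\begin{lemma}\label{Lem:Liou}
If $(A,\alpha)$ and $(K,\lambda)$ are Liouville and $q(n)\to0$, then $(A\wr_YK,\mu)$ is Liouville.
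\end{lemma}

\begin{proof}
Let $\tau\ge1$ be the first time with $o\bar w_\tau=o$. It is finite almost surely. The law of $w_\tau$ is $(\alpha+\alpha')/2$, where $\alpha'$ is carried by elements with $o\bar g=o$ and $g_o=\id$. Such elements commute with $A$, so the Markov operators $P_\alpha$ and $P_{\alpha'}$ commute.

A bounded $\mu$-harmonic function $f$ satisfies $f=\frac12(P_\alpha+P_{\alpha'})f$ by optional stopping. Iterating $m$ times and expanding gives
\[
\|(P_\alpha-P_{\alpha'})f\|_\infty\le2^{-m}\sum_j\Big|\binom mj-\binom m{j-1}\Big|\,\|f\|_\infty\longrightarrow0.
\]
Thus $P_\alpha f=f$, and then $P_\lambda f=f$. So $f$ is constant on the left cosets of both $A$ and $K$. These subgroups generate the group, so $f$ is constant.
\end{proof}

From now on $A=(\Z/N)\wr D_\infty$, where $D_\infty$ is generated by a translation $t$ and a reflection $s$. Let $\alpha$ be the average of the uniform measures on $\Z/N$ and on $\{\id,t,t^{-1},s\}$. This walk is Liouville by Lemma \ref{Lem:Liou}. The group $A$ is generated by torsion elements, and the $N^L$ products $c_1tc_2t\cdots c_Lt$ with $c_i\in\Z/N$ are distinct.

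\subsection{Matching lamps}
We show that both walks can record the same long block of increments in a single lamp. Independent walks almost never do this.

\begin{proposition}\label{Prop:match}
Let $\rho_0<1$, and suppose that $q(n)\ge cn^{-\gamma}$ for some $0<\gamma<1/4$. If $N$ is large enough, then $\limsup_nd_n(\rho)>0$ for all $\rho\le\rho_0$. If such a bound on $q$ holds for every $\gamma>0$, then this upper limit equals $1$.
\end{proposition}

\begin{proof}
\emph{The test.} For $\id\ne z\in A$, let $m(z)$ be the probability that some lamp of $w_n$ equals $z$. Then $\sum_zm(z)\le n$. Hence $W=\{z\ne\id:m(z)\le n^{-2}\}$ omits at most $n^3+1$ elements of $A$. Let $\mathcal T$ be the set of pairs of group elements that have a common lamp value in $W$, possibly at different sites. Then
\begin{equation}\label{Eq:test}
(\mu_n\times\mu_n)(\mathcal T)\le\sum_{z\in W}m(z)^2\le1/n.
\end{equation}

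\emph{Good blocks.} Let $L=\lceil4\log n/\log N\rceil$. Call an interval of $2L$ times good if both walks have there the same increments $c_1,t,\dots,c_L,t$, and their product lies in $W$. Let $\zeta$ be the probability that a given interval is good. We have $\mu(c_i)\ge1/(4N)$, $\mu(t)\ge1/16$ and $N^L\ge n^4$. So for large $n$,
\[
\zeta\ge\tfrac12\big((1-\rho_0)^2/64\big)^L\ge cn^{-\delta},\qquad\delta=\frac{4\log(64/(1-\rho_0)^2)}{\log N}.
\]
Fix $N$ so large that $\delta<1-4\gamma$.

Let $\bar q(k)$ be the probability that $o\bar w_j\ne o$ and $o\bar w_j'\ne o$ for all $1\le j\le k$. For one walk this has probability at least $q(k)/2$. The two walks are independent and identically distributed given the environment of shared increments. Hence $\bar q(k)\ge q(k)^2/4$.

Put $M=\lfloor n/(14L)\rfloor$ and $t_j=\lceil n/3\rceil+4L(j-1)$ for $1\le j\le M$. The intervals $J_j=(t_j,t_j+2L]$ lie in $[n/3,2n/3]$. Let $E_j$ be the event that $J_j$ is good and that, for both walks,
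\[
o\,\bar\xi_{t_j}^{-1}\cdots\bar\xi_i^{-1}\ne o\quad(1\le i\le t_j),\qquad
o\,\bar\xi_{t_j+2L+1}\cdots\bar\xi_i\ne o\quad(t_j+2L<i\le n).
\]
On $E_j$, the lamp of $w_n$ at $o\bar w_{t_j}^{-1}$ is changed only during $J_j$. It therefore equals the product of the increments in $J_j$. The same holds for $w_n'$, so $(w_n,w_n')\in\mathcal T$.

\emph{The second moment.} Let $Z=\sum_j\mathbf 1_{E_j}$. By independence and the symmetry of $\pi^\rho$,
\[
\Pb(E_j)\ge\zeta\,\bar q(n)^2,\qquad
\Pb(E_j\cap E_{j+l})\le\zeta^2\,\bar q(\lceil n/3\rceil)^2\,\bar q(Ll)^2.
\]
For the second bound, keep only the constraints before $J_j$, after $J_{j+l}$, and on the first and last $Ll$ steps between the two intervals. The first bound gives
\[
\E Z\ge M\zeta\bar q(n)^2\ge cn^{1-\delta-4\gamma}/\log n\longrightarrow\infty.
\]

Fix $\eta\in(2\gamma,1/2)$. The sequence $k^\eta\bar q(k)$ is unbounded. So there are infinitely many $n$ with $\bar q(k)\le(n/k)^\eta\bar q(n)$ for all $1\le k\le n$. For large such $n$ we have $n\le15LM$, and hence
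\[
\E Z^2\le\E Z+2\cdot45^{2\eta}\zeta^2\bar q(n)^4\sum_{l=1}^M(M-l)\Big(\frac Ml\Big)^{2\eta}\le\E Z+C_\eta(\E Z)^2.
\]
Here $C_\eta=45^{2\eta}/((1-\eta)(1-2\eta))$, by comparison with an integral. Since $\pi_n^\rho(\mathcal T)\ge(\E Z)^2/\E Z^2$, we deduce from \eqref{Eq:test} that $\limsup_nd_n(\rho)\ge1/C_\eta$. If the bound on $q$ holds for every $\gamma>0$, keep $N$ fixed and let $\eta\to0$. Then $C_\eta\to1$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:counter}}
(1) We use an action that Bartholdi and Erschler \cite{BE} used to construct Liouville groups of exponential growth. Let $X$ be the orbit of $1^\infty$ under the Grigorchuk group $G$. Put $K=G\times G$, $Y=X\times X$ and $o=(1^\infty,1^\infty)$. Let $\lambda=\lambda_0\times\lambda_0$, where $\lambda_0$ gives mass $3/8$ to $\id$, mass $1/4$ to $a$, and mass $1/8$ to each of $b,c,d$.

By the description in Section \ref{Sec:Grig}, $X$ is a half-line with endpoint $1^\infty$, and the $\lambda_0$-chain crosses each incident edge with probability $1/4$. This chain is the lazy simple random walk on $\Z$, folded by $x\sim-1-x$. Hence the return probabilities at $o$ satisfy $u_k\asymp1/(k+1)$, and so $q(n)\to0$. Decomposing at the last visit to $o$ gives
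\[
1=\sum_{k=0}^{2n}u_k\,q(2n-k)\le Cq(n)\log n+\frac Cn\sum_{j<n}q(j).
\]
Thus $q(n)\ge c/\log n$ for large $n$. By Proposition \ref{Prop:match}, for large $N$ the walk on $\Gamma=A\wr_YK$ has $\limsup_nd_n(\rho)=1$ for all $\rho\le\rho_0$. Lemma \ref{Lem:Grig} shows that $(K,\lambda)$ is Liouville. By Lemma \ref{Lem:Liou}, so is $(\Gamma,\mu)$.

It remains to show that every homomorphism $\chi:\Lambda\to\Z$ on a finite index subgroup is zero. We may assume that $\Lambda$ is normal. Fix $y\in Y$. The orbits of $\Lambda\cap K$ on $Y$ are infinite, so some $k\in\Lambda\cap K$ moves $y$. For $z\in A_y$, the element $zkz^{-1}k^{-1}$ lies in $\Lambda$, and it acts on $A_y$ by conjugation as $z$ does. Therefore $\chi|_{A_y\cap\Lambda}$ is invariant under conjugation by $A_y$.

Composing the transfer with $\chi$ then gives a homomorphism $A_y\to\Z$ that equals $[A_y:A_y\cap\Lambda]\,\chi$ on $A_y\cap\Lambda$. It vanishes because $A$ is generated by torsion elements. Finally, $K$ is a torsion group, so every element of $\Lambda$ has a positive power in $\bigoplus_y(A_y\cap\Lambda)$. Hence $\chi=0$.

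\smallskip
(2) Choose $0<\gamma<1/4$ with $1-\gamma/2\le\beta$. We use the piecewise mother groups of Amir and Vir\'ag \cite[Sections 5 and 6, in particular Corollary 24]{AV}. They provide a group $K$ generated by torsion elements, a $K$-set $Y$, and a symmetric finitely supported generating measure $\lambda$ with the following properties. First, $q(n)\asymp n^{-\gamma}$. Second, for the $\lambda$-random walk $k_n$, the inverted orbit $O_n=\{ok_j^{-1}:0\le j\le n\}$ satisfies
\[
\E|O_n|+H(O_n)+H(k_n)=O(n^{1-\gamma}).
\]
The group $\Gamma=A\wr_YK$ is generated by torsion elements, so $\Hom(\Gamma,\Z)=0$. For large $N$, Proposition \ref{Prop:match} gives the claim on $d_n(\rho)$.

To bound $H(\mu_n)$, reveal the number of $\lambda$-steps, the element $\bar w_n$, the inverted orbit $O$ of the projected walk, and the number $\ell_y$ of $\alpha$-steps made at each site $y\in O$. These data have entropy $O(n^{1-\gamma}\log n)$. Given them, the lamps are independent with laws $\alpha_{\ell_y}$. By Section \ref{Sec:examples}, $H(\alpha_\ell)\le C\sqrt\ell$. So the lamps contribute at most
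\[
C\,\E\sum_{y\in O}\sqrt{\ell_y}\le C\sqrt{n\,\E|O|}=O(n^{1-\gamma/2}).
\]
Thus $H(\mu_n)=O(n^\beta)$. \qed

\appendix
\section{Homomorphisms onto $\Z$}\label{App}

The following is the central limit obstruction of \cite{BB}, applied along multiples of the period. The case of $D_\infty$ with period two appears in \cite{BB,BT}.

\begin{proposition}\label{Prop:hom}
Let $\mu$ be generating with finite second moment. If there is a nonzero homomorphism $\chi:\Gamma_0\to\Z$, then $\liminf_kd_{kp}(\rho)>0$ for every $\rho\in(0,1)$.
\end{proposition}

\begin{proof}
The pair $(\chi(w_{kp}),\chi(w'_{kp}))$ is a sum of $k$ independent copies of $(\chi(w_p),\chi(w_p'))$. The variance $v$ of $\chi(w_p)$ is finite. It is positive: otherwise $\chi(w_p)$ would be constant, the constant would be zero because the walk can return to $\id$, and $\chi$ would vanish.

Given the environment of shared increments, $\chi(w_p)$ and $\chi(w_p')$ are independent with the same law. Their covariance is therefore the variance of their conditional mean. With probability $(1-\rho)^p$ no increment is resampled, so this covariance is at least $(1-\rho)^pv>0$.

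Consider the event that both $\chi(w_{kp})$ and $\chi(w_{kp}')$ exceed their mean. By the central limit theorem, its probability tends to a limit greater than $1/4$. Under $\mu_{kp}\times\mu_{kp}$ the limit is $1/4$.
\end{proof}

\end{document}
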